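# On $p$-adic limits of spheres and the new doomsday conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, at every prime $p$, the limit of the Adams spectral sequence of the sphere along a geometric progression of internal degrees with ratio $p$. The limit computes the stable cohomotopy of the perfected automorphism group of the additive formal group, which acts as a Morava stabilizer group of infinite height. In particular, Adams differentials of bounded length stabilize along $\mathrm{Sq}^0$-families. We deduce Minami's new doomsday conjecture, with uniform differentials and on every line, for all families which are not Bocksteins. The proof combines Frobenius descent for polynomial functors with spherical Witt vectors.

## 1. Introduction

### 1.1. Results

One purpose of Hopkins' Picard group is to give a meaning to $p$-adic limits of spheres [Str, HMS]. At finite height $n$, the spheres $S^{2p^{nr}t}$ converge as $r\to\infty$ to an invertible $K(n)$-local spectrum, which corresponds to a character of the Morava stabilizer group. The algebraic Picard group was computed by Barthel–Schlank–Stapleton–Weinstein [BSSW].

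At infinite height the Picard group is only $\mathbb Z$ [KS], and contains no such limits. Yet the Hopf invariant and Kervaire invariant problems both concern the $\mathbb F_p$-local sphere near the dimensions $2p^rt$. This article shows that a limit does exist at infinite height, at the level of Adams spectral sequences, and identifies it.

Let $A$ be the mod $p$ Steenrod algebra, and write $E_k^{s,n}(\mathbb S)$ for the Adams spectral sequence, with $E_2^{s,n}=\operatorname{Ext}_A^{s,n}$. Let $P=\mathbb F_p[\xi_1,\xi_2,\dots]$ be the polynomial part of the dual Steenrod algebra $A_*$. Then $U=\operatorname{Spec}P$ is the group of strict automorphisms of the additive formal group. We give $\xi_i$ the *weight* $p^i-1$. Internal degree is $\epsilon$ times weight, where $\epsilon=1$ for $p=2$ and $\epsilon=2$ otherwise.

The perfection $P_{\mathrm{perf}}=\mathbb F_p[\xi_i^{1/p^\infty}]$ is graded by $\mathbb N[1/p]$. For $t>0$ in this monoid, put

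$$\mathcal H^s_t=H^s(U_{\mathrm{perf}})_t=\operatorname*{colim}_r H^s(U)_{p^rt},\qquad n_r=\epsilon p^rt .$$

We call an element $a\in\mathcal H^s_t$ a *family*. It determines classes $a_r\in \operatorname{Ext}_A^{s,n_r}$ for $r\gg0$, each the image of the previous one under $P^0$ (or $\mathrm{Sq}^0$).

Apply spherical Witt vectors $\mathbb W$ to the cobar construction of $P_{\mathrm{perf}}$, and take the part of weight $t$:

$$\Omega_t=\operatorname{Tot}\,\mathbb W(P_{\mathrm{perf}}^{\otimes\bullet})_t .$$

We think of $\Omega_t$ as the stable cohomotopy spectrum of $BU_{\mathrm{perf}}$ in weight $t$. It has an Adams spectral sequence (§2.2) with

$$E_2^{s,c}(\Omega_t)=\bigoplus_{i}\mathcal H^i_t\otimes\operatorname{Ext}_A^{s-i,c}.$$

**Theorem A.** *Fix $p$, $t$ and $m$. For all sufficiently large $r$, the assignment $a\otimes y\mapsto a_ry$ induces isomorphisms*

$$E_k^{s,c}(\Omega_t)\;\cong\;E_k^{s,\,n_r+c}(\mathbb S)\qquad(2\le k\le m,\ \ s\le m,\ \ |c|\le m),$$

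*and these commute with all differentials in this range.*

Our main application is to the *new doomsday conjecture* of Minami [Min1], in the form asserting that a nonzero family contains only finitely many permanent cycles. On the lines $s=1$ and $s=2$ this is the asymptotic form of the Hopf invariant and Kervaire invariant theorems.

Witt vectors provide an integral version of $\mathcal H^s_t$, namely

$$\mathcal W^s_t=H^s\bigl(\pi_0\mathbb W(P_{\mathrm{perf}}^{\otimes\bullet})_t\bigr).$$

Call a family a *Bockstein* if it is the reduction of a torsion class of $\mathcal W^s_t$. Equivalently, it is a boundary in the Bockstein spectral sequence. The Bocksteins form a subspace $\mathcal B^s_t\subset\mathcal H^s_t$.

**Theorem B.** *Let $p$, $s$ and $t>0$ be arbitrary.*

1. *If $a\in\mathcal H^s_t$ is not a Bockstein, then there are an integer $k\geq2$, finitely many classes $y_i\in\operatorname{Ext}_A$, and families $b^i\in\mathcal H^*_t$ such that*
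$$d_k(a_r)=\sum_i b^i_r\,y_i\neq0\qquad\text{for all }r\gg0 .$$
2. *We have $\dim\mathcal B^s_t+\dim\mathcal B^{s+1}_t=\dim\mathcal H^s_t$. In particular, if $\mathcal H^{s-1}_t=0$, then (1) applies to every nonzero $a\in\mathcal H^s_t$.*

Uniform differentials of this kind were conjectured by Burklund–Xu [BX], with a single product as target. Their theorem that $h_j^3$ does not survive for large $j$ becomes an immediate special case (Example 2.4.1).

We do not prove the conjecture for the Bocksteins, which include the Kervaire family. For these we obtain an exact criterion for the existence of a uniform differential (Proposition 2.3.1).

Theorem A also shows that classes are not hit by differentials. Recall that at $p=2$ the classes $h_1h_j$, for $j\geq3$, detect Mahowald's elements $\eta_j$ [Mah].

**Corollary C.** *Let $p=2$, and let $z$ be any permanent cycle with $h_1z\neq0$ in $E_\infty$. Then $h_1h_jz\neq0$ in $E_\infty$ for all $j\gg0$.*

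On the $E_2$-page, Theorem A is an algebraic statement, which holds uniformly in $t$.

**Theorem D.** *For each $s$ there is a constant $C$ with the following property. For all integers $t\geq0$, $r\geq C$ and $|c|\le p^{r-C}$, the Frobenius map $H^s(U)_{p^rt}\to H^s(U)_{p^{r+1}t}$ and the multiplication map*

$$\bigoplus_i H^i(U)_{p^rt}\otimes\operatorname{Ext}_A^{s-i,c}\longrightarrow\operatorname{Ext}_A^{s,\,\epsilon p^rt+c}$$

*are isomorphisms.*

At $p=2$, the first assertion confirms Hưng's conjecture [Hun] that $\mathrm{Sq}^0$ is eventually an isomorphism on each line. Stabilization of the $E_2$-term along families was also anticipated in [BX].

### 1.2. Main ideas of the proof

Theorem D is proved by descending along the Frobenius of $U$, one $p$-adic digit of the weight at a time. The method is modeled on the generic cohomology of algebraic groups [CPSK]. The difficulty is that $U$ has infinite dimension, so that a single generator $\xi_i$ can span arbitrarily many digits. We show that the coefficients arising in the descent are polynomial functors of one standard representation. At each step, nontrivial coefficients either use up a cohomological degree or drop in polynomial degree. They therefore cannot persist through a long run of zero digits.

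For Theorem A we need a map of spectra inducing this isomorphism. In the Picard spectrum of a Postnikov truncation of $\mathbb S$, a sphere of highly divisible dimension is a strictly commutative element. This allows us to move the homotopy of the Adams resolution from degree $n_r$ down to degree zero, while keeping the $\mathbb E_\infty$-structure. The rule $x\mapsto(x^{p^r})_r$ maps $P_{\mathrm{perf}}$ into the resulting ring. As in Fontaine's construction of the map $\theta$, it lifts uniquely to Witt vectors.

Theorem B then reduces to the statement that $\mathcal W^s_t$ is torsion. By Theorem D, a class modulo $p^m$ is defined on a quotient of $U$ of dimension $m+O(1)$. That quotient is built from only $O(\log m)$ vector groups, so its cohomology in degree $s$ is killed by $p^{O(\log m)}$. Letting $m$ grow excludes classes of infinite order.

## 2. The limit spectra

In this section we construct $\Omega_t$ and its spectral sequence. We then deduce Theorem B and Corollary C from Theorems A and D and a finiteness theorem. These three results are proved in §§3–5. All spectra are $p$-local, and $H=H\mathbb F_p$.

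### 2.1. Spherical Witt vectors

Graded objects are graded by $\mathbb N[1/p]$. Let $R=\mathbb F_p[M]$ be the perfection of a polynomial algebra on homogeneous generators, with $M$ its monoid of monomials. Define $\mathbb W(R)$ to be the graded $\mathbb E_\infty$-ring $\mathbb S[M]$, completed at $p$ in each weight.

**Lemma 2.1.1.** *Let $B$ be a connective graded $\mathbb E_\infty$-ring such that each $B_t$ is $p$-complete and each $\pi_0B_t$ is $p$-adically complete and separated. Then*

$$\operatorname{Map}(\mathbb W(R),B)\simeq\operatorname{Hom}(R,\pi_0B/p).$$

*Proof.* This is the graded form of [Lur, Example 5.2.7]. As shown there, the $\mathbb E_\infty$-cotangent complex of a perfect $\mathbb F_p$-algebra over $\mathbb F_p$ vanishes. Hence $p$ acts invertibly on the cotangent complex of $\mathbb S[M]$, which is connective. Maps out of $\mathbb S[M]$ therefore lift uniquely along square-zero extensions by weightwise $p$-complete modules. Apply this to the tower $\pi_0B/p^m$, and then to the Postnikov tower of $B$. ∎

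In particular $\mathbb W$ is functorial for all graded ring maps. We obtain a cosimplicial graded $\mathbb E_\infty$-ring

$$X^\bullet=\mathbb W(P_{\mathrm{perf}}^{\otimes\bullet}),\qquad \Omega_t=\operatorname{Tot}X^\bullet_t .$$

Each $X^k_t$ is the $p$-completion of a sum of copies of $\mathbb S$, and $\pi_0X^\bullet_t/p$ is the cobar complex computing $\mathcal H^*_t$.

### 2.2. The spectral sequence

For a cosimplicial spectrum $Y^\bullet$, let $E(Y^\bullet)$ be the spectral sequence of the complete filtration $F^c=\operatorname{Tot}\tau_{\geq c}Y^\bullet$. We index it so that $E_2^{s,c}=H^s(\pi_cY^\bullet)$ and $d_k$ has bidegree $(k,k-1)$. By décalage, it is the Bousfield–Kan spectral sequence from $E_2$ on [Lev, §6]. For $Y^\bullet=H^{\otimes\bullet+1}$ it is the Adams spectral sequence.

Define

$$E(\Omega_t)=E(X^\bullet_t\otimes H^{\otimes\bullet+1}).$$

The homotopy of this cosimplicial spectrum is $(P_{\mathrm{perf}}^{\otimes\bullet})_t\otimes A_*^{\otimes\bullet}$, so the Eilenberg–Zilber theorem gives the $E_2$-term stated in the introduction. It vanishes for $c<0$, and by Theorem D it is finite in each bidegree. Since each $X_t^k$ is connective and $p$-complete, we have $F^0=\Omega_t$. The projection to $F^0/F^1$ defines a Hurewicz map, which factors as

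$$\pi_{-s}\Omega_t\longrightarrow\mathcal W^s_t\longrightarrow\mathcal H^s_t .\tag{2.2.1}$$

### 2.3. Conjectures and results

The algebra $\bigoplus\mathcal H^s_t$ is also known as the cohomology of the complete Steenrod algebra; see [Pal]. The principal earlier results on the new doomsday conjecture treat one family at a time:

| Line | Prime | Family | Reference |
|---|---|---|---|
| 1 | all | $h_j$ | Adams [Ada], Liulevicius, Shimada–Yamanoshita |
| 2 | $p\geq5$ | $b_j$ | [Rav1] |
| 2 | $p=2$ | $h_j^2$ | [HHR] |
| 2 | $p=3$ | $b_j$ | announced by OpenAI; see [Xie, §9.4.5] |
| 3 | $p=2$ | $h_j^3$ | [BX] |
| 4 | $p=2$ | $e_j$ | [LL] |

In addition, Minami [Min2] proved an analogue for classes detected on the iterated transfer. Bruner's power operation formulas [Bru] produce candidate differentials along families, whose targets must then be shown to be nonzero.

**Proposition 2.3.1.** *For $a\in\mathcal H^s_t$, the following are equivalent.*

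1. *The family $a$ is not in the image of $\pi_{-s}\Omega_t$.*
2. *The family $a$ supports a uniform nonzero differential, as in Theorem B(1).*
3. *For some $k$, infinitely many $a_r$ fail to survive to $E_k$.*

*Proof.* The class $a\in\pi_{-s}(F^0/F^1)$ is a permanent cycle in $E(\Omega_t)$ exactly when it lifts to every $\pi_{-s}(F^0/F^c)$. These groups are finite, so in that case the lifts can be chosen compatibly, and $a$ lifts to $\pi_{-s}\Omega_t$.

Thus (1) says that $d_ka\ne0$ in $E(\Omega_t)$ for some $k$. Represent $d_ka$ by $\sum b^i\otimes y_i$. Theorem A then gives (2), which clearly implies (3). If (1) fails, Theorem A shows that for each $k$ almost all $a_r$ survive to $E_k$, so (3) fails. ∎

Uniform differentials therefore exist on all nonzero families if and only if the composite (2.2.1) is always zero. The corresponding statement for a finite group follows from the Segal conjecture. We prove a rational form of it in §5.

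**Theorem 2.3.2.** *For all $s$ and all $t>0$, the group $\mathcal W^s_t$ is finite.*

*Proof of Theorem B, assuming Theorems A, D and 2.3.2.* By finiteness, $\mathcal B^s_t$ is the whole image of $\mathcal W^s_t$. Part (1) follows from (2.2.1) and Proposition 2.3.1. For part (2), use the exact sequence

$$0\to\mathcal W^s_t/p\to\mathcal H^s_t\to\mathcal W^{s+1}_t[p]\to0$$

and the equality $\dim G[p]=\dim G/p$ for a finite abelian group $G$. ∎

### 2.4. Applications at the prime 2

Let $p=2$, and write $h_j=[\xi_1^{2^j}]\in\mathcal H^1_{2^j}$ for $j\in\mathbb Z$. We use the description of $\operatorname{Ext}_A^{s}$ for $s\le4$ recorded in [Lin].

**Example 2.4.1.** Since $h_0h_1=0$, we have $\mathcal H^2_3=0$. So the family $h_0^3\in\mathcal H^3_3$ supports a uniform nonzero differential. Burklund and Xu determine this differential and its exact range [BX].

**Example 2.4.2.** The indecomposable families $d,e,p,D_3,p'$ on the 4-line have weights $9,21,37,65,73$, up to powers of 2. The first Bockstein $\beta$ is a derivation. It satisfies $\beta h_j=h_{j-1}^2$, because Teichmüller lifts obey

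$$[x+y]\equiv[x]+[y]+2[x^{1/2}y^{1/2}]\pmod 4.$$

- In weight $9$, the group $\mathcal H^3$ is spanned by $\beta(h_0h_3)$.
- In weights $21,37,73$, it is spanned by $h_0h_2h_4$, $h_0h_2h_5$, $h_0h_3h_6$ respectively, and $\beta$ is nonzero on each.
- In weight $65$, it has basis $h_{-1}^2h_6,\ h_0h_5^2$. The sum of these is $\beta(h_0h_6)$, and each maps to $h_{-1}^2h_5^2\neq0$.

In every case $\beta$ is exact at $\mathcal H^3$, so $\mathcal B^4=\beta\mathcal H^3$ consists of decomposables. Theorem B therefore applies to all five families.

*Proof of Corollary C.* Let $S^1_\bullet$ be the simplicial circle. An element of $U(\mathbb F_2)$ with $\xi_1=1$ defines a map from $S^1_\bullet$ to the nerve of $U(\mathbb F_2)$. This gives a cosimplicial ring map $P_{\mathrm{perf}}^{\otimes\bullet}\to\mathbb F_2^{S^1_\bullet}$.

Apply Lemma 2.1.1 to the graded ring which is $(\mathbb S^\wedge_2)^{S^1_\bullet}$ in every weight. We obtain a map

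$$X^\bullet_1\otimes H^{\otimes\bullet+1}\longrightarrow(H^{\otimes\bullet+1})^{S^1_\bullet}.$$

The spectral sequence of the target is $E(\mathbb S)\oplus\sigma E(\mathbb S)$, where $\sigma$ generates $H^1(S^1)$. The map sends $h_0\otimes y$ to $\sigma y$.

Take $y=h_1z\in\operatorname{Ext}_A^{s}$. Since $y$ is not a boundary, neither is $h_0\otimes y$. A class in filtration $s+1$ can only be hit by $d_k$ with $k\le s+1$. By Theorem A, $h_jy$ is not a boundary for $j\gg0$. It is a permanent cycle because $h_1h_j$ and $z$ are. ∎

## 3. Frobenius descent for the stabilizer group

This section proves Theorem D. We first identify the coefficients which arise from one step of Frobenius descent, and then run two inductions on them.

### 3.1. Polynomial functors of the standard representation

A representation of $U$ means a graded $P$-comodule. The standard representation $V$ has basis $e_0,e_1,\dots$, with $e_n$ of weight $p^n-1$, and coaction

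$$e_n\mapsto\sum_{i\le n}\xi_{n-i}^{p^i}\otimes e_i .$$

Let $K=\operatorname{Spec}P/(\xi_i^p)$ be the Frobenius kernel, so that $U/K\cong U$. For a representation $M$ of $U$, let $M^{(1)}$ be the corresponding representation of $U/K$, with weights multiplied by $p$. Write $\langle v\rangle$ for a shift of weights by $v$. Then

$$H^*(U/K,M^{(1)}\langle v\rangle)_w=H^*(U,M)_{(w-v)/p},\tag{3.1.1}$$

where the right side is zero unless $p\mid w-v$.

Put $V'=V/\mathbb F_pe_0$. The formula for the coaction shows two things. First, $V'\cong V^{(1)}\langle p-1\rangle$. Second, $U$ embeds in $\operatorname{Hom}(V',\mathbb F_pe_0)\rtimes\operatorname{GL}(V')$, and $K$ is exactly the Frobenius kernel of the vector group $\operatorname{Hom}(V',\mathbb F_pe_0)$.

In this section a *functor* is a strict polynomial functor over $\mathbb F_p$, of bounded degree and with finite-dimensional values [FS]. We extend functors to all vector spaces by filtered colimits. Every functor has finite length, and there are finitely many simple functors of each degree.

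**Lemma 3.1.2.** *Let $\Phi$ be a simple functor of degree $d$. Each $H^e(K,\Phi(V))$ has a finite $U/K$-stable filtration whose quotients have the form $\Psi(V)^{(1)}\langle v\rangle$, with $\Psi$ simple and $v\geq0$. Moreover:*

1. *if $e=0$ and $d>0$, then $\deg\Psi<d$;*
2. *if $e>0$ and $d=0$, then $v>0$.*

*Proof.* For a vector space $Y$, let $K_Y$ be the Frobenius kernel of $\operatorname{Hom}(Y,\mathbb F_p)$, acting on $\mathbb F_p\oplus Y$. By [Jan, I.4],

$$H^e(K_Y,\mathbb F_p)=\begin{cases}S^e(Y),&p=2,\\ \bigoplus_{i+2j=e}\Lambda^i(Y)\otimes S^j(Y^{(1)}),&p>2.\end{cases}$$

Decompose $\Phi(\mathbb F_p\oplus Y)=\bigoplus_{i=0}^d\Phi_i(Y)$ by degree in $Y$, so that $\Phi_d=\Phi$. The associated increasing filtration is $K_Y$-stable, with trivial action on its quotients. It gives a spectral sequence

$$H^*(K_Y,\mathbb F_p)\otimes\Phi_i(Y)\Longrightarrow H^*(K_Y,\Phi(\mathbb F_p\oplus Y))$$

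in the category of functors of $Y$.

For $Y=V'$ the filtration is $U$-stable, and $U/K$ acts on the first page through its action on $V'$. Hence $H^e(K,\Phi(V))$ has a finite filtration with quotients

$$\Psi(V')=\Psi(V)^{(1)}\langle(p-1)\deg\Psi\rangle,\qquad\Psi\text{ simple}.$$

This proves the first assertion and (2).

For (1), suppose first that $\Phi=\Psi^{(1)}$ is a Frobenius twist. Then $K$ acts trivially on $\Phi(V)=\Psi(V)^{(1)}$, and we use the one-step filtration.

Otherwise, use the filtration above. Its quotients for $e=0$ are subfunctors of the $\Phi_i$, and we must show that the one for $i=d$ vanishes. If it does not, it is all of $\Phi$, by simplicity. The invariants of $K_Y$ are graded by degree in $Y$, so $K_Y$ then fixes $\Phi(Y)\subset\Phi(\mathbb F_p\oplus Y)$.

Thus the subspace $\operatorname{Hom}(Y,\mathbb F_p)$ of $\mathfrak{gl}(\mathbb F_p\oplus Y)$ annihilates $\Phi(Y)$. So do $\operatorname{Hom}(\mathbb F_p,Y)$ and $\operatorname{End}(\mathbb F_p)$, for degree reasons. Taking brackets, $\mathfrak{gl}(Y)$ annihilates $\Phi(Y)$. The action of $\operatorname{GL}(Y)$ therefore factors through Frobenius. Taking $\dim Y\geq d$, we conclude that $\Phi$ is a Frobenius twist, a contradiction. ∎

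### 3.2. Vanishing below a highly divisible weight

Call a pair of integers $(c,r)$ *$C$-small* if $\max(|c|,1)\le p^{r-C}$. We always take $C\geq1$.

Consider the Hochschild–Serre spectral sequence of $K\subset U$ in weight $c+p^rt$. By Lemma 3.1.2 and (3.1.1), its terms of total degree $s$ are built from the groups

$$H^{s-e}(U,\Psi(V))_{c'+p^{r-1}t},\qquad c'=(c-v)/p .\tag{3.2.1}$$

For given $s$ and $d$, only finitely many triples $(e,\Psi,v)$ occur. Suppose that $(c,r)$ is $C$-small and $c'$ is an integer. We will use two observations:

- if $v<p^b$, then $(c',r-1)$ is $(C-b-1)$-small;
- if $v=0$ and $c\neq0$, then $(c',r-1)$ is still $C$-small.

**Proposition 3.2.2.** *Given $s$ and $d$, there is a $C$ such that $H^s(U,\Phi(V))_{c+p^rt}=0$ whenever $\deg\Phi\le d$, $t\in\mathbb Z$, $c<0$, and $(c,r)$ is $C$-small.*

*Proof.* We may assume that $\Phi$ is simple of degree $d$. We use induction on $s$, and for fixed $s$ on $d$. In (3.2.1) we have $c'<0$. For large $C$, the terms with $e>0$ vanish by induction on $s$. If $d>0$, the terms with $e=0$ vanish by induction on $d$, using Lemma 3.1.2(1).

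If $d=0$, we find that $H^s(U)_{c+p^rt}$ is a quotient of $H^s(U)_{c/p+p^{r-1}t}$, and is zero if $p\nmid c$. The constant $C$ does not change in this step. So we may repeat it until $c$ is prime to $p$. ∎

**Corollary 3.2.3.** *Given $s$, the Frobenius map $H^s(U)_{p^{r-1}t}\to H^s(U)_{p^rt}$ is an isomorphism for all integers $t$, once $r$ is large enough.*

*Proof.* Take $d=0$ and $c=0$ in (3.2.1). For $e>0$ we have $c'<0$ by Lemma 3.1.2(2). By Proposition 3.2.2, these terms vanish in total degree at most $s$. Hence inflation from $U/K$ is an isomorphism in degree $s$. ∎

### 3.3. The product formula

For a representation $M$, let $\mathcal E(M;c,w)$ be the cone of the multiplication map

$$R\Gamma(U)_w\otimes R\Gamma(U,M)_c\longrightarrow R\Gamma(U,M)_{w+c}.$$

It is exact in $M$ and lies in cohomological degrees at least $-1$.

**Proposition 3.3.1.** *Given $s$ and $d$, there is a $C$ such that $\mathcal E(\Phi(V);c,p^rt)$ has no cohomology in degrees at most $s$, whenever $\deg\Phi\le d$ and $(c,r)$ is $C$-small.*

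*Proof.* Again take $\Phi$ simple of degree $d$, and use induction on $s$ and then on $d$. The statement is empty for $s\le-2$.

By Corollary 3.2.3, for large $C$ we may replace $R\Gamma(U)_{p^rt}$ by $R\Gamma(U/K)_{p^rt}$ without changing the cone in degrees at most $s$. The equivalence

$$R\Gamma(U,M)\simeq R\Gamma(U/K,R\Gamma(K,M))$$

is linear over $R\Gamma(U/K)$. So the new cone is the analogue of $\mathcal E$ for $U/K$, with coefficients in the complex $R\Gamma(K,\Phi(V))$.

Filter this complex by its truncations and apply Lemma 3.1.2. Up to a term in degrees greater than $s$, the cone is a finite extension of complexes

$$\mathcal E(\Psi(V);c',p^{r-1}t)[-e],\qquad 0\le e\le s+1 .$$

For large $C$, those with $e>0$ or $d>0$ vanish in degrees at most $s$, by induction.

It remains to treat the term with $e=d=0$. If $c=0$, the original multiplication map is the identity. If $c\ne0$, the term is $\mathcal E(\mathbb F_p;c/p,p^{r-1}t)$, or zero if $p\nmid c$. We finish as in Proposition 3.2.2. ∎

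*Proof of Theorem D.* The first assertion is Corollary 3.2.3. For $p=2$ we have $A_*=P$, and the second is Proposition 3.3.1 with trivial coefficients.

For odd $p$, use the Cartan–Eilenberg spectral sequence of $P\to A_*\to\Lambda(\tau_0,\tau_1,\dots)$, see [Rav2, §4.4]:

$$H^{i}(U,S^eV)_w\Longrightarrow\operatorname{Ext}_A^{i+e,\,2w+e}.$$

It is linear over $H^*(U)$. The cone of the multiplication map is therefore filtered by the complexes $\mathcal E(S^eV;(c-e)/2,p^rt)[-e]$. Only $e\le s+1$ matters in degrees at most $s$, so Proposition 3.3.1 applies. ∎

## 4. The comparison map

This section proves Theorem A. We lift the isomorphism of Theorem D to a map of cosimplicial spectra, treating all large $r$ at once.

### 4.1. Highly divisible spheres are strict

**Lemma 4.1.1.** *Fix $M\geq0$. There are an integer $N=2p^a$ and a functor $B$ from $\mathbb E_\infty$-rings to $N\mathbb N$-graded $\mathbb E_\infty$-rings, with natural equivalences*

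$$B(R)_n\simeq\tau_{[0,M]}\Sigma^{-n}R,$$

*such that the product on $\pi_*B(R)$ is induced by the product on $\pi_*R$.*

*Proof.* Call a graded spectrum connective if its $n$-th piece is $n$-connective for all $n$. This defines a $t$-structure compatible with the tensor product. Start with the graded $\mathbb E_\infty$-ring which is $R$ in every degree, take its connective cover, and truncate above $M$. The result is a graded $\mathbb E_\infty$-algebra over $\Lambda=\tau_{\le M}\mathbb S$, with pieces $\tau_{[n,n+M]}R$.

The Picard spectrum $\operatorname{pic}(\Lambda)$ has $\pi_1=\mathbb Z_{(p)}^\times$. Its higher homotopy groups are finite $p$-groups, and vanish above degree $M+1$. Consider the homomorphism $\mathbb Z\to\pi_0\operatorname{pic}(\Lambda)$ sending $1$ to $\Sigma^{-1}\Lambda$. The obstruction to lifting it to a map of spectra lies in

$$[H\mathbb Z,\ \Sigma\tau_{\geq1}\operatorname{pic}(\Lambda)].$$

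The contribution of $\pi_1$ to this group is a subquotient of $H^2(H\mathbb Z;\mathbb Z_{(p)}^\times)=\{\pm1\}$. The other contributions are finite $p$-groups. So the obstruction is killed by some $N=2p^a$.

We obtain a symmetric monoidal functor $\ell\colon N\mathbb Z\to\operatorname{Mod}_\Lambda$ with $\ell(n)\simeq\Sigma^{-n}\Lambda$. Set

$$B(R)_n=\ell(n)\otimes_\Lambda\tau_{[n,n+M]}R .$$

A generator of $\ell(N)$ and its powers give the required equivalences. ∎

### 4.2. Passage to the limit

For a sequence of spectra or groups, write $\prod'_rY_r=\operatorname{colim}_j\prod_{r\geq j}Y_r$. Put

$$Y_r^\bullet=\tau_{[0,M]}\Sigma^{-n_r}H^{\otimes\bullet+1}.$$

**Proposition 4.2.1.** *There is a map of cosimplicial spectra*

$$X_t^\bullet\otimes H^{\otimes\bullet+1}\longrightarrow\textstyle\prod'_rY_r^\bullet$$

*which in homotopy degrees $0,\dots,M$ sends $x\otimes y\in(P_{\mathrm{perf}}^{\otimes\bullet})_t\otimes A_*^{\otimes\bullet}$ to $(x^{p^r}y)_{r\gg0}$.*

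*Proof.* Let $B_r^\bullet$ be $B(H^{\otimes\bullet+1})$, regraded along the injective homomorphism $N\mathbb N\to\mathbb N[1/p]$ given by $n\mapsto n/(\epsilon p^r)$. Form $B^\bullet_\infty=\prod'_rB_r^\bullet$ in graded $\mathbb E_\infty$-rings. Since $N$ divides $n_r$ for large $r$, its piece of weight $t$ is $\prod'_rY_r^\bullet$.

The ring $B^\bullet_\infty$ is connective, and its homotopy groups are $\mathbb F_p$-vector spaces. The rule $x\mapsto(x^{p^r})_{r\gg0}$ defines a map of cosimplicial graded rings

$$P_{\mathrm{perf}}^{\otimes\bullet}\longrightarrow\pi_0B_\infty^\bullet .$$

The mapping spaces in Lemma 2.1.1 are discrete, so this lifts uniquely to a cosimplicial map $X^\bullet\to B_\infty^\bullet$.

There is also the diagonal map from $H^{\otimes\bullet+1}$ to the weight zero piece $\prod'_r\tau_{\le M}H^{\otimes\bullet+1}$ of $B^\bullet_\infty$. Multiplying the two maps gives the result. ∎

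### 4.3. Proof of Theorem A

Take $M=m+m^2$. Let $\phi_r(a\otimes y)=a_ry$. By Theorem D, for large $r$ this is an isomorphism

$$\phi_r\colon E_2^{s,c}(\Omega_t)\longrightarrow E_2^{s,n_r+c}(\mathbb S)$$

throughout the box $s\le M$, $|c|\le M$. Both sides are finite, and both vanish for $c<0$.

For classes $x,y$ on an $E_2$-page, write $d_kx=y$ if both survive to $E_k$ and the equality holds there. We claim that, for large $r$ and all $x,y$ in the box,

$$d_kx=y\quad\Longrightarrow\quad d_k\phi_r(x)=\phi_r(y).\tag{4.3.1}$$

The functor $\prod'$ is exact and commutes with Postnikov truncation. It also commutes with totalizations of spectra that are uniformly bounded above. Therefore $E(\prod'_rY_r^\bullet)=\prod'_rE(Y_r^\bullet)$. Proposition 4.2.1 gives a map of spectral sequences from $E(\Omega_t)$ to this one, and on $E_2$ it is $(\phi_r)_r$.

Hence each relation $d_kx=y$ yields $d_k\phi_r(x)=\phi_r(y)$ in $E(Y_r^\bullet)$, for all large $r$. The box contains only finitely many relations, so one bound on $r$ suffices for all of them.

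Now $E(Y_r^\bullet)$ is the spectral sequence of the subquotient $F^{n_r}/F^{n_r+M+1}$ of the filtration defining $E(\mathbb S)$. A relation $d_kx'=y'$, with $x'$ in internal degree $n$, says that $x'$ has a lift to $F^n/F^{n+k-1}$ whose boundary is $y'$. This depends only on the filtered spectrum $F^n/F^{n+k}$. So the relation holds in $E(\mathbb S)$ as well, which proves (4.3.1).

We finish by induction on the page. Suppose that, in the box of size $M'\le M$, the map $\phi_r$ identifies the subgroups of cycles and boundaries which define $E_k$. By (4.3.1), the induced isomorphism on $E_k$ commutes with every $d_k$ whose source and target lie in that box. It therefore identifies the cycles and boundaries defining $E_{k+1}$ in the box of size $M'-k$. Since $M-(2+3+\dots+m)\geq m$, Theorem A follows. ∎

## 5. The Witt vector cohomology of the stabilizer group

It remains to prove Theorem 2.3.2. We compare the size of the quotient of $U$ on which a class modulo $p^m$ is defined with the exponent of the cohomology of that quotient.

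For a perfected polynomial algebra $R$, the ring $W_m(R)$ of truncated Witt vectors is graded, with $W_m(R)_t=\pi_0\mathbb W(R)_t/p^m$. Each element of $W_m(R)_t$ is uniquely of the form $\sum_{i<m}p^i[x_i]$ with $x_i\in R_t$. For a perfect affine group scheme $G$, write $H^*(G,W_m)$ for the cohomology of $W_m(\mathcal O(G)^{\otimes\bullet})$.

Let $U_n\subset U$ be the normal subgroup defined by $\xi_1=\dots=\xi_{n-1}=0$, and put $G_n=(U/U_n)_{\mathrm{perf}}$.

### 5.1. Descent to a finite-dimensional quotient

**Lemma 5.1.1.** *Given $s$ and $t$, there is a constant $n_0$ such that, for every $m\geq1$, the inflation map*

$$H^s(G_{m+n_0},W_m)_t\longrightarrow H^s(U_{\mathrm{perf}},W_m)_t$$

*is surjective.*

*Proof.* Write $P_r=P^{1/p^r}\subset P_{\mathrm{perf}}$. By Theorem D there is an $r$ such that, for every $r'\geq r$, the complex $(P_{\mathrm{perf}}^{\otimes\bullet}/P_{r'}^{\otimes\bullet})_t$ has no cohomology in degrees at most $s$.

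Consider the subcomplex

$$D^\bullet=W_m(P_r^{\otimes\bullet})_t\ \subset\ W_m(P_{\mathrm{perf}}^{\otimes\bullet})_t .$$

It consists of the sums $\sum_{i<m}p^i[x_i]$ with $x_i\in(P_{r+i}^{\otimes\bullet})_t$. The quotient by $D^\bullet$ is thus filtered by the complexes $(P_{\mathrm{perf}}^{\otimes\bullet}/P_{r+i}^{\otimes\bullet})_t$ for $0\le i<m$. So every class in $H^s(U_{\mathrm{perf}},W_m)_t$ is represented in $D^\bullet$.

An element of $P_{r+m}^{\otim\bullet}$ of weight $t$ can involve $\xi_n$ only if $p^n-1\le p^{r+m}t$. Choose $n_0$ with $p^{n_0}>p^rt+1$. Then $D^\bullet\subset W_m(\mathcal O(G_{m+n_0})^{\otimes\bullet})$. ∎

### 5.2. An exponent bound

**Lemma 5.2.1.** *For $s\geq1$, the group $H^s(G_n,W_m)$ is killed by $p^{s^2\lambda}$, where $\lambda=\lceil\log_2n\rceil$.*

*Proof.* Let $R$ be a perfect $\mathbb F_p$-algebra. The coordinates $\xi_i,\dots,\xi_{2i-1}$ are additive on $U_i$, so $(U_i/U_{2i})(R)$ is an $\mathbb F_p$-vector space. Thus $G_n(R)$ has a normal series of length $\lambda$ with elementary abelian quotients.

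The integral homology of an elementary abelian $p$-group is killed by $p$ in positive degrees. In the Hochschild–Serre spectral sequence of an extension with such a kernel, the $j$ terms of total degree $j$ lying off the base are therefore killed by $p$. By induction on $\lambda$, the group $H_j(G_n(R);\mathbb Z)$ is killed by $p^{j\lambda}$ for $j\geq1$.

Now work in the abelian category of functors from countable perfect $\mathbb F_p$-algebras to abelian groups. By Yoneda's lemma, the functor $\mathbb Z[G_n^k]$ is projective, and

$$\operatorname{Hom}(\mathbb Z[G_n^k],W_m)=W_m(\mathcal O(G_n)^{\otimes k}).$$

The bar complex therefore gives a spectral sequence

$$\operatorname{Ext}^i\bigl(H_j(G_n(-);\mathbb Z),\,W_m\bigr)\Longrightarrow H^{i+j}(G_n,W_m).$$

The functor $H_0=\mathbb Z$ is projective, so it contributes only in degree zero. The remaining terms of total degree $s$ are killed by $p^{j\lambda}$, for $1\le j\le s$. The bound follows. ∎

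### 5.3. Proof of Theorem 2.3.2

The complex $\pi_0X^\bullet_t$ consists of torsion-free, $p$-adically complete groups. By Theorem D, its reduction modulo $p$ has finite cohomology in each degree. Hence $\mathcal W^s_t$ is a finitely generated $\mathbb Z_p$-module. It is zero for $s=0$, because $t>0$.

Let $s\geq1$. For every $m$ there is an injection

$$\mathcal W^s_t/p^m\hookrightarrow H^s(U_{\mathrm{perf}},W_m)_t .$$

By Lemmas 5.1.1 and 5.2.1, the target is killed by $p^{s^2\lceil\log_2(m+n_0)\rceil}$. For large $m$ this exponent is smaller than $m$, so $\mathcal W^s_t$ has no summand $\mathbb Z_p$. Thus $\mathcal W^s_t$ is finite. This completes the proof of Theorem 2.3.2, and with it the proof of Theorem B. ∎
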